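# Rank-maximal matchings and the real-weighted assignment problem in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed ε > 0, we compute a rank-maximal matching and all rank-maximal pairs deterministically in time $O(m^{1+\varepsilon})$, regardless of the number of ranks. The same algorithm solves the assignment problem with arbitrary real weights in strongly polynomial time $O(m^{1+\varepsilon})$, improving the $O(mn+n^2\log n)$ bound of the Hungarian method. Both results are cases of one theorem on lexicographically optimal flows with polynomially bounded capacities.

## 1. Introduction

A matching of applicants to posts is *rank-maximal* if it has the most rank-1 edges, subject to this the most rank-2 edges, and so on. It is *fair* if it has maximum size, subject to this the fewest edges of the worst rank, then the fewest of the next worst rank, and so on. Ghosal, Nasre and Nimbhorkar [8] described the set of all rank-maximal matchings and computed the *rank-maximal pairs*, the edges that lie in at least one of them.

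These are assignment problems with exponentially large weights. The almost-linear minimum-cost flow algorithms [3, 4, 5] pay for the number of bits in the weights, so they lose a factor $r$, the number of ranks. They give no bound for real weights.

To my knowledge, the best previous bounds for $n$ vertices and $m\ge n$ edges are the following.

| Problem | Previous bound |
|---|---|
| Rank-maximal matching and pairs | $O(\min(n+r,r\sqrt n)\,m)$ [11, 8], or $r\,m^{1+o(1)}$ using [5] once per rank |
| Fair matching | $\tilde O(r\sqrt n\,m)$ [10], or $r\,m^{1+o(1)}$ likewise |
| Assignment with real weights | $O(mn+n^2\log n)$ [7] |
| Single-source shortest paths with real, possibly negative, lengths | $O(mn)$ deterministic (Bellman–Ford); $m^{1+o(1)}$ randomized [9], following [6] |

**Theorem 1.** Consider a feasible flow network with integer capacities and demands. Let $c^1,\dots,c^r$ be nonzero real cost vectors, given by their nonzero entries. Let $m$ be the total number of vertices, arcs and nonzero cost entries, and suppose that capacities and demands have magnitude $m^{O(1)}$.

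For every fixed ε > 0, a deterministic algorithm finds, in time $O(m^{1+\varepsilon})$, an integral flow $x$ that lexicographically minimizes $(c^1\cdot x,\dots,c^r\cdot x)$. It also finds every arc used by some such flow.

- (a) For real costs, time counts the operations $+,-,\times,\div$ and comparisons. On rational inputs all numbers have polynomial size, so the algorithm is strongly polynomial.
- (b) For integer costs of magnitude $m^{O(1)}$, the bound holds on a RAM with $O(\log m)$-bit words.

**Corollary 2.** Every problem in the table can be solved deterministically in time $O(m^{1+\varepsilon})$. For the first two rows this holds on a word RAM, also with ties and with quotas on posts.

The bound on capacities is used in an essential way: the theorem does not cover maximum flow with real capacities.

**Method.** We run a dual interior-point method with a single potential function, which is never reset when the objective or its scale changes. It takes $m^{1+o(1)}$ steps in total. Each step moves along a cut, or along an approximately shortest vector of reduced costs in a weighted $\ell_1$ norm. The main work is to maintain that vector dynamically for arbitrary real costs.

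The cut steps come from the dual method of van den Brand et al. [3]; see also the energy argument of Li and Wice [13]. The alternation of steps follows predictor–corrector methods [16]. Discarding provably unused arcs goes back to Tardos [17], and iteration bounds independent of bit length are studied in [1]. Recursion on a small core graph is in the spirit of [15, 5]. The new ingredients are the single-potential analysis (Section 4), potentials that remain accurate under edge deletions (Section 5), and the regression data structure (Section 6).

## 2. Conventions and cited tools

Fix $0<\delta<1/2$ and put $R=m^\delta$. We assume $m$ is large. The symbol γ denotes a factor $m^{o(1)}$, which may depend on δ and may change between occurrences. All roundings produce integers of magnitude $m^{O(1)}$, after rescaling, and are done by binary search.

Graphs are loopless oriented multigraphs. Write $(Bz)_e=z_{\mathrm{head}(e)}-z_{\mathrm{tail}(e)}$, and let $\partial S$ be the set of edges with exactly one end in $S$. Edge *weights* $u_e$ are positive integers of magnitude $m^{O(1)}$, and $\|a\|_u=\sum_e u_e|a_e|$. For a graph $H$ with weights $u$ and real costs $c$, linear programming duality gives

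$$\operatorname{opt}(H):=\min_z\|c+Bz\|_u=\max\{c\cdot \zeta: B^{\top}\zeta=0,\ |\zeta|\le u\}.\tag{1}$$

An *update* inserts or deletes an edge. Each dynamic graph has a size parameter $k$ with $R\le k\le m$. It has $O(k)$ edges at all times and, by recycling names of isolated vertices, $O(k)$ vertices. Operation sequences have polynomial length.

We use five deterministic results. In each, the numbers are polynomially bounded, and $k$ is the size of the graph.

**T1** [4]. An optimal integral minimum-cost flow and optimal integral dual potentials can be computed in time $k\gamma$.

**T2** [3, §1.2]. Under edge deletions, one can report in total time $k\gamma$ when a flow of cost at most a given threshold ceases to exist.

**T3** [3, §1]. Under $k$ updates to a weighted undirected graph $H$, one can maintain in total time $k\gamma$ a weighted tree $T$ with $V(T)\supseteq V(H)$. For all disjoint $X,Y\subseteq V(H)$, it satisfies
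$$\operatorname{mincut}_H(X,Y)\le\operatorname{mincut}_T(X,Y)\le\gamma\operatorname{mincut}_H(X,Y).$$

**T4** [3, Definition 5.2 and Theorem 5.4]. There is a structure for a weighted undirected graph under updates, a changing vertex vector $g$ with sum zero, and a vertex potential $y$. It maintains an implicit set $C$ and a number $\hat u\ge u(\partial C)$ with
$$g(C)/\hat u\le\gamma^{-1}\min_S g(S)/u(\partial S).$$
On request it adds $\eta\mathbf 1_C$ to $y$, for $0<\eta\le1/\hat u$. It then returns every edge for which $u_e(By)_e$ has changed by at least a given threshold since the edge was inserted or last returned. Initialization takes time $k\gamma$. For thresholds $m^{-o(1)}$, the amortized time and output size per operation are γ.

**T5** [12]. In an undirected graph with positive lengths under updates, γ-approximate shortest paths can be reported. This takes time $k\gamma$ initially, γ per update or query, and γ per reported edge.

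We also use top trees [2], Euler-tour trees, and the multicommodity flow-cut theorem [14].

## 3. The data structures

Let $T$ be a rooted forest on a superset of $V(H)$, with edge weights $w$ and edges oriented from parent to child. For an edge $f$, let $S_f$ be the vertex set of the subtree below $f$.

We say that $T$ *carries* $H$ if the ends of each edge of $H$ lie in one tree and $u(\partial S_f)\le w_f$ for all $f$. In that case, for all $z$ on $V(T)$,

$$B_Hz=\sum_f (B_Tz)_f\,B_H\mathbf 1_{S_f},\qquad\text{so}\qquad \|B_Hz\|_u\le\|B_Tz\|_w.\tag{2}$$

**Lemma 3 (forest).** Under $t$ updates to $H$, one can maintain in total time $(k+t)\gamma$ a rooted forest $T$ of depth at most $h=O(\log m)$ that carries $H$. Moreover, every $z$ on $V(H)$ has an extension $\hat z$ to $V(T)$ with $\|B_T\hat z\|_w\le\gamma\|B_Hz\|_u$.

*Proof.* Let $\gamma_0$ be the factor in T3. Multiply the weights by an integer $\Gamma>\gamma_0|V(H)|$ and join a new vertex to all vertices by edges of weight 1. Apply T3, restarting every $k$ updates.

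A tree edge of weight less than Γ separates no edge of $H$, so remove all such edges. Divide the other weights by Γ, round up, and cap them at a fixed upper bound on $u(E(H))$. The resulting forest $T_1$ carries $H$.

Each indicator $\mathbf 1_S$ has an extension of norm at most $4\gamma_0u(\partial S)$. This includes the case $u(\partial S)=0$, where the minimum cut in the tree uses only removed edges. Summing over level sets gives the extension property for every $z$.

To reduce the depth, maintain top trees for $T_1$. These form a binary hierarchy of height $O(\log m)$ of subtrees, called clusters. Each cluster has at most two boundary vertices, and an update changes $O(\log m)$ clusters.

Going up the hierarchy, eliminate each vertex $v$ in the first cluster where it is not a boundary vertex. Inductively, each child cluster has been reduced to at most one edge. That edge joins its boundary vertices and has the minimum weight on the path between them. So $v$ has at most two incident edges $va,vb$, of weights $\beta_1\ge\beta_2$, where a missing edge has weight 0. Make $a$ the parent of $v$ in $T$, with weight $\beta_1+\beta_2$, and replace the two edges by $ab$ with weight $\beta_2$. If $v$ has no edge, it is a root. We have

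$$\beta_1|z_v-z_a|+\beta_2|z_v-z_b|\le(\beta_1+\beta_2)|z_v-z_a|+\beta_2|z_a-z_b|.$$

Hence the norm of $z$ in $T$ is at least its norm in $T_1$, and $T$ carries $H$. Conversely, each edge of $T$ contributes at most twice the norm of $z$ on its cluster. So the norm grows by a factor $O(\log m)$. Parents are eliminated later than their children, so the depth is $O(\log m)$. ∎

Detaching or attaching a subtree changes $O(h)$ of the sets $S_f$, if detachments are processed first. So we can maintain all sums $g(S_f)$ of a vertex vector $g$ in time $O(h)$ per change to $T$ or to one entry of $g$.

The next two structures keep a real *counter* $a_e$ on each edge. It is zero at insertion and can be read exactly. A structure *reports with tolerance* θ if each operation returns a list of edges, and $a_e$ changes by at most $\theta/u_e$ over any run of operations during which $e$ is present and not listed. All tolerances are $m^{-o(1)}$.

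**Lemma 4 (monitor).** One can store a graph $H$ and a weighted rooted forest $T$ with $k\gamma$ vertices, both under updates, and support the following operation. Whenever $T$ carries $H$ and $|\eta|w_f\le2$, Toggle$(f,\eta)$ adds $\eta B_H\mathbf 1_{S_f}$ to the counters. The structure reports with tolerance θ, and $t$ operations take time $(k+t)\gamma$.

*Proof.* Keep the exact vertex potentials in Euler-tour trees for $T$. This supports exact reads.

For reporting, use T4 with threshold θ/4, and let $\gamma_0$ be its factor. Give it three kinds of edges:

- the edges of $H$;
- the edges of $T$, with a common polynomial weight larger than $3\gamma_0$ times any possible $w_f$;
- a star of total weight at most 1 from a new vertex, for connectivity. (All weights can be rescaled to integers.)

To toggle $f$ with η > 0, temporarily lower its weight to $w_f$. Set $g=-1$ at its child, $g=1$ at its parent, and $g=0$ elsewhere. The set $S_f$ has ratio at most $-1/(3w_f)$. Hence the implicit set $C$ has $g(C)=-1$ and $\hat u\le3\gamma_0w_f$. It therefore cuts $f$ and no other forest edge, so $B_H\mathbf 1_C=B_H\mathbf 1_{S_f}$. Thus $O(\gamma_0)$ requests implement the toggle. For η < 0, negate $g$.

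We pass T4 the amount η rounded to a sufficiently fine inverse-polynomial precision. The accumulated rounding error in any $u_ea_e$ is then less than θ/4. ∎

**Theorem 5 (tracker).** Let $H$ be a graph under updates, with at most $m$ edges and with real costs $c$. One can maintain a number $Z$ and, implicitly, a vector $\Delta\in c+\operatorname{im}B$ with
$$\|\Delta\|_u\le Z\le\alpha\operatorname{opt}(H),\qquad \alpha=m^{o(1)}.$$
For $\eta\ge0$ with $\eta Z\le1$, Advance$(\eta)$ adds $\eta\Delta$ to the counters. The structure reports with tolerance θ, and α does not depend on θ. Any $t$ updates and advances, with their reports, take time $(m+t)R^2\gamma$. Each read takes time γ.

We prove Theorem 5 in Sections 5 and 6.

## 4. The algorithm

First remove the capacities. Replace an arc $vw$ of capacity $b$ by a new vertex of demand $b$, with uncapacitated arcs from $v$ and from $w$, and lower the demand of $w$ by $b$. The arc from $v$ inherits the costs and represents the original flow. Let $m$ now denote the size of this acyclic instance.

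Multiply the demands $d$ by $m^3$ and put $U=m^3+\|d\|_1$. For a set $A$ of arcs, let
$$Q(A)=\{x\ge0: B^{\top}x=d,\ \operatorname{supp}x\subseteq A\}.$$
Let $Q_0=Q(E)$, and let $Q_i$ be the face of $Q_{i-1}$ on which $c^i$ is minimized. By integrality of network flows, every coordinate of a vertex of $Q_i$ is either 0 or in $[m^3,U]$.

Let α ≥ 1 bound the approximation factors of both Lemma 3 and Theorem 5. Put
$$\kappa=\frac1{4\alpha^2},\quad \theta=\frac\kappa{20},\quad \psi(s)=\ln\frac1{ms}+\frac1{Us},\quad \omega(s)=-\psi'(s)=\frac1s+\frac1{Us^2}.$$

**State.** We keep a set $A$ of active arcs and a slack $s_e>0$ on each. Initially $A=E$ and $s_e=1/U$. Each active arc has a recorded slack $\bar s_e$, initially $s_e$, and the weight $u_e=\lceil\omega(\bar s_e)\rceil$.

On the weighted graph $(V,A)$ we run a forest, a monitor and a tracker, with tolerance θ. The true slack $s_e$ is $\bar s_e$ plus the two counters of $e$. We maintain the sums $g(S_f)$ for $g=d-B^{\top}u$, and the list of forest edges with $|g(S_f)|>\kappa w_f$.

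To *refresh* $e$, read $s_e$. If $s_e\ge1/(2m)$, delete $e$ from $A$ permanently. Otherwise set $\bar s_e=s_e$, and delete and reinsert $e$ with its new weight.

**Phase $i$, for $i=1,\dots,r$.** Give the tracker the costs $c^i$ by refreshing the active arcs in the supports of $c^{i-1}$ and $c^i$, where $c^0=0$. Then repeat the following while $Z>0$.

1. If some $f$ has $|g(S_f)|>\kappa w_f$, set $v=-\operatorname{sign}(g(S_f))\,B\mathbf 1_{S_f}$ and $L=w_f$. Otherwise set $v=\Delta$ and $L=Z$.
2. Choose $\eta\in[\theta/(2L),\theta/L]$. Add $\eta v$ to $s$, using Toggle or Advance.
3. Read each reported arc, and refresh it if $|s_e-\bar s_e|\ge\theta/u_e$.

Reports produced by refreshes are treated as in step 3 before the next step is taken.

For a vertex $x^*$ of $Q_0$, define
$$\Phi_{x^*}=\sum_{e\in A}\bigl(x^*_es_e+\psi(s_e)\bigr).$$
Initially this is at most $\Phi_0:=m(2+\ln U)=O(m\log m)$. The algorithm never evaluates it.

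**Lemma 6.** Let $x^*$ be any vertex of $Q_i$. Throughout phases $1,\dots,i$:

- $x^*$ is supported on $A$;
- $0\le\Phi_{x^*}\le\Phi_0$, and all weights are $m^{O(1)}$;
- each step decreases $\Phi_{x^*}$ by at least $\kappa\theta/4$, and no refresh increases it.

At the end of phase $i$, we have $Q(A)=Q_i$.

*Proof.* We use induction on $i$, and within a phase on the operations. A vertex of $Q_i$ is a vertex of $Q_{i-1}$, so earlier phases are covered. During phase $i$ we have $Q(A)\subseteq Q_{i-1}$. So, while $x^*$ is supported on $A$, it minimizes $c^i$ over $Q(A)$.

*Stability.* When $e$ was last inspected or refreshed, it was left with $|s_e-\bar s_e|<\theta/u_e$. Since then each of its two counters has moved by at most $\theta/u_e$. A step has $\|\eta v\|_u\le\eta L\le\theta$. Hence, along the whole step,
$$|s_e-\bar s_e|\le4\theta/u_e\le4\theta\bar s_e.$$
In particular $0<s_e<1/m$. Since $u_e\ge m\ge1/\theta$, we also get $|\omega(s_e)-u_e|\le10\theta u_e$. Integrating along the step shows that $\Phi_{x^*}$ changes by at most
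$$\eta\,(x^*-u)\cdot v+10\theta\eta L.\tag{3}$$

*Descent.* We claim that $(x^*-u)\cdot v\le-\kappa L$. For a cut step, the left side equals $-|g(S_f)|$, and the claim is immediate.

Otherwise $|g(S_f)|\le\kappa w_f$ for all $f$. Since $g=B^{\top}(x^*-u)$, equation (2) and Lemma 3 give, for every $z$,
$$|g\cdot z|=\Bigl|\sum_f(B_T\hat z)_f\,g(S_f)\Bigr|\le\kappa\alpha\|Bz\|_u.$$
By duality there is φ with $B^{\top}\varphi=g$ and $|\varphi|\le\kappa\alpha u$. Thus $x=u+\varphi$ lies in $Q(A)$ and satisfies $x\ge u/2$.

Let ζ attain the maximum in (1) for the costs $c^i$. Then $x-\zeta/2\in Q(A)$, so
$$c^i\cdot(x^*-x)\le-\tfrac12\,c^i\cdot\zeta\le-\frac Z{2\alpha}.$$
The vector $x^*-x$ is a circulation and $\Delta\in c^i+\operatorname{im}B$. Therefore
$$(x^*-u)\cdot\Delta=c^i\cdot(x^*-x)+\varphi\cdot\Delta\le-\frac Z{2\alpha}+\kappa\alpha Z\le-\kappa Z.$$
This proves the claim. So (3) is at most $-\eta L\kappa/2\le-\kappa\theta/4$.

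*Deletions and weights.* Since $s_e<1/m$, the term of $e$ in $\Phi_{x^*}$ is at least $x_e^*s_e+1/(Us_e)>0$. So deleting an arc does not increase the potential. Also $s_e\ge1/(U\Phi_0)$, which bounds the weights. If a deleted arc had $x^*_e>0$, its term would be at least $m^3/(2m)>\Phi_0$, which is impossible.

*End of the phase.* The phase ends because the potential is nonnegative. At that point $Z=0$, so $c^i\in\operatorname{im}B$ on $A$, and $c^i$ is constant on $Q(A)$. Since $Q_i\subseteq Q(A)\subseteq Q_{i-1}$, we get $Q(A)=Q_i$. ∎

**Running time.** Apply Lemma 6 to a vertex of $Q_r$. All phases together take at most $4\Phi_0/(\kappa\theta)=m\gamma$ steps.

Phase changes cause $O(m)$ refreshes. Any other refresh of $e$ requires weighted movement at least θ on $e$ since its previous refresh. A step has total weighted movement at most θ, so there are at most as many such refreshes as steps.

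By Lemmas 3 and 4 and Theorem 5, the total time is $mR^2\gamma$. This is $O(m^{1+\varepsilon})$ for $\delta\le\varepsilon/3$.

Finally, undo the scaling and find an integral $x\in Q(A)$ by T1. An arc of $A$ is used by some point of $Q(A)$ exactly when its ends lie in the same strong component of the residual graph of $x$ on $A$. This proves Theorem 1, apart from Theorem 5 and the claims on number sizes (Section 7).

## 5. Potentials that survive deletions

With real costs, a single deletion can decrease $\operatorname{opt}(H)$ by an arbitrarily large factor. We construct one potential that is accurate on most edges, up to a polynomial factor, after every small set of deletions. The first ingredient recovers numbers from corrupted measurements of their differences.

**Lemma 7.** For $N=O(m)$ points one can list pairs of points, each point lying in at most γ pairs, with the following property. Given real measurements $\mu_{ij}=-\mu_{ji}$ on the listed pairs, one can compute $y\in\mathbb R^N$ in time $N\gamma$ such that, for all $x\in\mathbb R^N$ and $\sigma\ge0$:

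> If $|\mu_{ij}-(x_j-x_i)|\le\sigma$ for all but $b$ listed pairs, then for some $t$ we have $|y_i-x_i-t|\le\gamma\sigma$ for all but $\gamma b$ points.

*Proof.* Let $K=2^{\lceil\sqrt{\log m}\rceil}$. By making at most $K$ copies of each point, we may assume that the points form the grid $[K]^\ell$, with $\ell=O(\sqrt{\log m})$. List the pairs that differ in exactly one coordinate. We prove the displayed statement with $40^\ell=m^{o(1)}$ in place of γ, by induction on ℓ. The case ℓ = 0 is trivial.

*Algorithm.* Write points as $(a,w)$ with $a\in[K]$. Each slice $a$ has $n=K^{\ell-1}$ points. Recursively compute a solution $y^a$ on each slice. For slices $a,a'$, form the list
$$L_{aa'}(w)=y^a(a,w)+\mu_{(a,w),(a',w)}-y^{a'}(a',w),$$
taking μ = 0 when $a=a'$. Its *width* is the least length of an interval that contains at least $0.8n$ of its entries.

Choose $a$ to minimize the $(K/2+1)$-st smallest width among the lists $L_{aa'}$. On each slice $a'$, output $y^{a'}+\operatorname{median}(L_{aa'})$. Each level of the recursion takes time $O(K^{\ell+1}\log m)$.

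*Analysis.* Put $\sigma'=40^{\ell-1}\sigma$, and let $t_{a'}$ be the shift given by induction for slice $a'$. Call a point *spoiled* if it is an exception in its slice, or lies in an inaccurate pair between slices. There are $W\le2\cdot40^{\ell-1}b$ spoiled points. If $W\ge Kn/20$, then $Kn\le40^\ell b$ and there is nothing to prove.

Otherwise more than half of the slices are *clean*, meaning that they have fewer than $n/10$ spoiled points. A list between two clean slices has width at most $6\sigma'$. So the chosen $a$ has width at most $6\sigma'$ with more than half of the slices, and in particular with some clean slice $j$. Let $o$ be the midpoint of the corresponding interval for $L_{aj}$.

Let $a'$ be clean. If $(a',w)$ and $(j,w)$ are both unspoiled, then
$$|L_{aa'}(w)-L_{aj}(w)-(t_j-t_{a'})|\le4\sigma'.$$
This holds even if slice $a$ is not clean, because $y^a(a,w)$ cancels. So at least $0.6n$ entries of $L_{aa'}$, and hence its median, lie within $7\sigma'$ of $o+t_j-t_{a'}$.

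With $t=o+t_j$, every unspoiled point of a clean slice therefore has error at most $8\sigma'$. At most $11W\le40^\ell b$ points remain. ∎

**Lemma 8.** There are integers $\beta=m^{o(1)}$ and $\Lambda=m^{O(1)}$ with the following property. Given a graph of size $O(k)$ with real costs $c$, one can compute $z$ in time $k\gamma$ such that, for all $z^*$ and $\sigma\ge0$:

> If $|(c+Bz^*)_e|\le\sigma$ on all but $q$ edges, then $|(c+Bz)_e|\le\Lambda\sigma$ on all but $\beta q$ edges.

*Proof.* Connect the components by bridges of cost zero. This preserves the hypothesis, since $z^*$ can be shifted separately on each component. Take the tree $T$ of Lemma 3 for unit weights.

*Pools.* A *slot* is a pair $(e,v)$, where $v$ is an end of $e$. It is located at $v$, and its true value is $z^*_v$. Place it in the *pool* of every node on the tree path from $v$ to the lowest common ancestor of the ends of $e$.

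For a tree edge $f$ from $X$ to its child $Y$, let $A_Y$ be the set of slots in both pools. It has one slot for each edge of $\partial S_f$. Let $I_v$ be the set of slots located at $v$. In each pool, list the pairs of Lemma 7.

*Routing the pairs.* If $f$ separates a listed pair, the slot located in $S_f$ belongs to $A_Y$. So $f$ separates at most $\gamma w_f$ pairs. Extending $\mathbf 1_S$ as in Lemma 3 shows that any vertex set $S$ separates at most $\gamma|\partial S|$ pairs. By the flow-cut theorem, for any edge lengths, the sum of the distances of all pairs is at most γ times the total edge length. Let $J=m^{o(1)}$ be an integer bounding the product of this factor and the factor in T5.

Start with unit lengths and route the pairs one at a time using T5, shortening walks to simple paths. Double the length of an edge after every $2J$ uses. Let $M$ be the total edge length at any moment. The paths chosen so far, measured when chosen, have total length at most $JM$. Each doubling adds $1/(2J)$ of the length used on that edge since its previous doubling. Hence $M\le|E|+M/2$. So $M\le2|E|$, every edge lies on $O(J\log m)$ paths, and the routing takes time $k\gamma$.

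*Solving the pools.* Measure each pair by the negative of the signed cost of its path. If the path avoids the $q$ exceptional edges, the measurement has error $O(k\sigma)$. At most $\gamma q$ paths meet an exceptional edge.

Lemma 7 gives a vector $y^X$ and a shift $t_X$ for each pool. Call an entry *wrong* if it differs by more than $\sigma_1=k\gamma\sigma$ from its true value plus $t_X$. There are at most $\gamma q$ wrong entries in total.

*Aligning the pools.* Put $\lambda=0$ at the root. For a child $Y$ of $X$ and for a vertex $v$, define
$$\lambda_Y=\lambda_X+\operatorname{median}_{A_Y}(y^X-y^Y),\qquad z_v=\lambda_v+\operatorname{median}_{I_v}y^v.$$
The median over an empty set is taken to be 0. Say that a nonempty $A_Y$ *fails* if at least half of its slots are wrong in pool $X$ or pool $Y$. Say that $I_v$ *fails* if at least half of its slots are wrong in pool $v$. For nonempty sets that do not fail,
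$$|(t_Y+\lambda_Y)-(t_X+\lambda_X)|\le2\sigma_1,\qquad |z_v-z_v^*-(t_v+\lambda_v)|\le\sigma_1.$$

Suppose that neither slot of $e$ lies in a failing set. Summing along the tree path of $e$ gives $|(c+Bz)_e|\le\sigma+(4h+2)\sigma_1$. Each wrong entry counts towards the failure of at most two sets. So the failing sets have total size at most four times the number of wrong entries, which is at most $\gamma q$. ∎

## 6. Proof of Theorem 5

We construct a tracker for graphs with at most $k$ edges, by recursion on $k$.

### 6.1 Splitting the edges

**Lemma 9.** Let $k>R^2$. One can maintain a partition $E(H)=E_0\cup F$ and a vector $\rho=c+Bz^0$ with
$$|F|\le\frac{k}{(2h+1)R},\qquad \|\rho|_{E_0}\|_u\le5\operatorname{opt}(H).$$
Time is divided into *stages*. Within a stage, $z^0$ is fixed, no edge changes part, and inserted edges enter $F$. For some $q\ge k/(R\gamma)$, there are $O(\log m)$ stages per $q$ updates. Each stage takes time $k\gamma$.

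*Proof.* Put $q=\lfloor k/((\beta+1)(2h+1)R)\rfloor$, and restart the following construction after every $q$ updates.

Compute $z$ by Lemma 8 and put $\rho^0=c+Bz$. Let $F$ consist of the $\beta q$ edges with largest $|\rho^0_e|$, or all edges if there are fewer. Let σ be the largest $|\rho^0_e|$ on $E_0$, or 0 if $E_0$ is empty.

Until the next restart, we have
$$\sigma\le\Lambda\operatorname{opt}(H).\tag{4}$$
Indeed, weights are at least 1. So an optimal potential for the current $H$ has reduced cost of magnitude at most $\operatorname{opt}(H)$ on every initial edge that has not been deleted. At most $q$ have been deleted, and Lemma 8 gives (4).

Let $W=m^{O(1)}$ bound the total weight. Round $\rho^0$ on $E_0$ to a vector $\bar\rho$ of multiples of $\sigma/(\Lambda W)$. If σ = 0, take $\bar\rho=0$. After rescaling, $\bar\rho$ is a polynomially bounded integer vector. By (4),
$$\|(\rho^0-\bar\rho)|_{E_0}\|_u\le\operatorname{opt}(H),\qquad\text{hence}\qquad \operatorname{opt}(E_0,\bar\rho)\le2\operatorname{opt}(H).$$

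At the start of a stage, use (1) and T1 to compute $\lambda=\operatorname{opt}(E_0,\bar\rho)$ and an optimal potential $\bar z$. Set $z^0=z+\bar z$. Use (1) and T2 to detect when deletions bring $\operatorname{opt}(E_0,\bar\rho)$ below λ/2, and then start a new stage. The rescaled optimum is a polynomially bounded integer, so there are $O(\log m)$ stages between restarts. During a stage,
$$\|\rho|_{E_0}\|_u\le\lambda+\operatorname{opt}(H)\le2\operatorname{opt}(E_0,\bar\rho)+\operatorname{opt}(H)\le5\operatorname{opt}(H).\qquad∎$$

**Base case.** If $k\le R^2$, run this construction with $q=0$ after every update. Then $F=\emptyset$. Take $\Delta=\rho$ and $Z=\|\rho\|_u$, keep the counters explicitly, and always report all edges. Each update or advance costs $R^2\gamma$.

### 6.2 The direction

For $k>R^2$, run Lemma 9. Maintain a forest $T$ and a monitor for the graph $(V,E_0)$.

Call a forest edge $f$ a *core edge* if $S_f$ contains an end of an edge of $F$. The core is maintained by subtree sums. Let $H'$ consist of

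- the core edges, with weights $w$ and cost zero;
- the edges of $F$, with weights $u$ and costs ρ.

It has at most $(2h+1)|F|\le k/R$ edges. Run an *inner* tracker on $H'$, with direction $\Delta'$, bound $Z'$ and factor $\alpha'$. The monitor and the inner tracker use tolerance $\theta'=\theta/(4h+2)$.

Let $z'$ be a potential that gives $\Delta'$. In each component of $T$ minus the core edges, only the top vertex can be incident to an edge of $H'$. So $z'$ extends to $V(T)$ by making it constant on these components. Define
$$\Delta=\rho+Bz',\qquad Z=\|\rho|_{E_0}\|_u+Z'.$$
On $F$ we have $\Delta=\Delta'$. On $E_0$, equation (2) gives
$$\Delta=\rho+\sum_{f\text{ core}}\Delta'_f\,B\mathbf 1_{S_f}.\tag{5}$$
Since $T$ carries $E_0$, it follows that $\|\Delta\|_u\le Z$.

For the upper bound on $Z$, take $z$ with $\|\rho+Bz\|_u=\operatorname{opt}(H)$. By Lemma 9, $\|(Bz)|_{E_0}\|_u\le6\operatorname{opt}(H)$. Extending $z$ by Lemma 3 shows that $\operatorname{opt}(H')\le\gamma\operatorname{opt}(H)$. Hence
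$$Z\le(5+\gamma\alpha')\operatorname{opt}(H).$$
The recursion has at most $1/\delta$ levels. So $\alpha=m^{o(1)}$, independently of θ.

### 6.3 Counters and reports

Advance$(\eta)$ advances the inner tracker by η. This is legal because $Z'\le Z$. Let τ be the sum of the advances in the current stage.

An edge of $F$ uses its inner counter, plus a stored offset. It is reported whenever the inner tracker reports it.

For a core edge $f$, let the *pending amount* $p_f$ be the change in its inner counter since $f$ was inserted or last flushed. To *flush* $f$, read $p_f$, call Toggle$(f,p_f)$ in the monitor, and reset $p_f$ to zero. By (5), the counter of $e\in E_0$ equals a stored offset plus

$$\tau\rho_e+(\text{monitor counter of }e)+\sum_{f\text{ core}}p_f\,(B\mathbf 1_{S_f})_e.\tag{6}$$

Flushing does not change (6). Only the at most $2h$ edges on the forest path of $e$ contribute to the sum, so a read needs $O(h)$ inner reads. We flush in two situations.

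1. **Reported core edges.** At the end of each operation, flush the core edges that the inner tracker has reported.
2. **Changes to $E_0$ or $F$.** When an edge enters or leaves either part, first compute the resulting changes to $T$. While the monitor still holds the old graph and forest, flush every core edge $f$ whose old set $S_f$ contains an end of that edge or of a changed forest edge. Then update the monitor and $H'$, deletions first.

Rule 2 makes $O(h)$ flushes per change. Any core edge that it does not flush stays in the core with the same weight and the same set $S_f$. So (6) remains valid.

By rule 1, $|p_f|w_f\le\theta'$ between operations. An advance adds at most 1 to this quantity, so every toggle is legal. Each forest edge $f$ on the path of $e$ has $w_f\ge u_e$. Hence, between operations, the sum in (6) has magnitude at most $2h\theta'/u_e$.

We report $e\in E_0$ whenever the monitor does. We also report it whenever $\tau|\rho_e|$ has grown by $\theta'/u_e$ since the stage began or since the last report of this kind; a priority queue detects this. Over a run of operations in which $e$ is not reported, (6) changes by at most
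$$(\theta'+\theta'+4h\theta')/u_e=\theta/u_e.$$

At a change of stage, absorb the terms $\tau\rho_e$ into the offsets, reset τ, and report all edges. Move the edges that change part. Delete and reinsert the edges of $F$ in $H'$ with their new costs. Adjust offsets so that all counters are preserved.

### 6.4 Running time

Let $t_j$ be the number of updates and advances at depth $j$ of the recursion, plus the size parameter at that depth.

A change of stage moves or reinserts $O(k/R)\le q\gamma$ edges, and there are $O(\log m)$ stages per $q$ updates. By Lemma 3, the forest changes at most $\gamma t_j$ times. Each change to the forest or to $F$ causes $O(h)$ updates to $H'$. Therefore
$$t_{j+1}\le\gamma t_j.$$
The number of levels is constant, so every $t_j$ is at most $(m+t)\gamma$.

A read causes $O(h)$ reads one level down and no other inner operation, so it costs γ. At depth $j$, stages cost $R\gamma t_j$, including their reports. The base level costs $R^2\gamma t_j$. The priority queue produces at most $1/\theta'$ reports per advance, amortized, because $\eta\|\rho|_{E_0}\|_u\le1$. All other work and reports at depth $j$ are bounded by
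$$\gamma\,\bigl(t_j+\text{number of reports at depth }j+1\bigr).$$

Handling a report causes no update at a deeper level. So the powers of $R$ do not multiply across levels, and the total time is $(m+t)R^2\gamma$. This proves Theorem 5. ∎

## 7. Number sizes and applications

**Theorem 1(a).** Take $\eta=\theta/L$ in Section 4. The tools T1–T5 receive only numbers with $O(\log m)$ bits. All other operations on reals are arithmetic operations and comparisons.

At each level, $z^0$ is a linear combination of that level's costs, with rational coefficients of polynomial size. Here we take each median to be an entry of its list. There are constantly many levels, so all costs, all values of $Z$ and all step lengths have polynomial size. Every counter, offset and accumulated potential is a signed sum of polynomially many step lengths and products of a step length with a cost. So these too have polynomial size.

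**Theorem 1(b).** For integer costs, omit Lemma 8 and the rounding in Lemma 9. That is, restart with $z=0$, $F=\emptyset$ and $\bar\rho=c$. The proof of Lemma 9 is unchanged, with zero rounding error. The potentials from T1, and hence all costs and values of $Z$ at all levels, are integers of magnitude $m^{O(1)}$. Choose each η to be a power of two. Then every number has $O(\log m)$ bits. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Represent matchings as integral circulations in the usual network: source to applicants, applicants to posts, posts to sink, and sink to source. Quotas become capacities, and can be capped at $n$.

- *Rank-maximal matchings.* For each rank $i$ that occurs, let $c^i$ be $-1$ on the edges of rank $i$ and 0 elsewhere. There are $m$ nonzero entries in total. Theorem 1(b) gives a rank-maximal matching and all rank-maximal pairs.
- *Fair matchings.* First maximize the flow on the return arc. Then minimize the number of edges of each rank, from worst to best.
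- *Assignment.* Apply Theorem 1(a) with one objective. For perfect matchings, use unit supplies and demands.
- *Shortest paths.* Discard the vertices not reachable from the source. A minimum-cost circulation with unit capacities has negative cost exactly when there is a negative cycle. If there is none, send one unit from the source to every other vertex at minimum cost, with capacities $n$. The optimum is the sum of the distances, so every arc carrying flow is tight for the distance function. A graph search in the support of the flow gives a shortest-path tree. ∎
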